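\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Multiple Points of Gaussian Random Fields and Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dalang, Lee, Mueller and Xiao proved that a class of Gaussian random fields has no multiple points in the critical dimension. We remove one of their three hypotheses and weaken another. Under a nondeterminism condition, we then show that a Borel set contains points of multiplicity $m$ with positive probability if and only if a certain capacity of the set is positive. This applies, in every dimension and for every $m\ge1$, to fractional Brownian motion, fractional Brownian sheets, and linear systems of stochastic heat and wave equations. For $m=1$ it characterizes the polar sets. We also obtain integral tests for general variance functions and prove a conjecture of Hakiki, Lee and Xiao.
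\end{abstract}

\maketitle

\section{Introduction}

Let $v=\{v(x),x\in T\}$, $T\subset\R^k$, be a continuous centered Gaussian random field whose components $v_1,\dots,v_d$ are independent and have the same law. For $m\ge1$, let $\mathcal M_m$ be the set of points of $\R^d$ with at least $m$ distinct preimages in $T$. Thus $\mathcal M_1$ is the range of $v$, and for $m\ge2$ the elements of $\mathcal M_m$ are the \emph{$m$-multiple points}. We ask which sets $F\subset\R^d$ meet $\mathcal M_m$ with positive probability.

Suppose that the increments of $v$ have exponents $\alpha_1,\dots,\alpha_k$ in the coordinate directions, and put $Q=\sum_j\alpha_j^{-1}$. For $F=\R^d$ the critical case is $mQ=(m-1)d$. The absence of multiple points in this case is due to Talagrand \cite{T98} for fractional Brownian motion, and was proved in \cite{DKNWX,DM} for the Brownian sheet. Dalang, Lee, Mueller and Xiao \cite[Theorem 2.5]{DLMX} extended it to fields satisfying three hypotheses: a decomposition into independent frequency bands, extra smoothness of certain covariances, and non-degeneracy.

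For general $F$ and Brownian motion, the answer is a capacity condition. This is Kakutani's theorem for $m=1$ and a theorem of Fitzsimmons and Salisbury \cite{FS} for $m\ge2$; see also Peres \cite{Peres}. Khoshnevisan and Shi \cite{KS} settled the case $m=1$ for the Brownian sheet, and \cite{DN} treats related hyperbolic equations. For other Gaussian fields, the known bounds on the probability of hitting $F$ are a capacity from below and a Hausdorff measure from above \cite{BLX,DKN}. Recent accounts of this gap are in \cite{DNP,HLX}. Lee, Song, Xiao and Yuan \cite{LSXY} proved that certain sets of the critical dimension $d-Q$ are polar. Landry, Lee and Pearcy \cite{LLP} showed that positive capacity is sufficient for a set to contain multiple points of fractional Brownian motion. For regularly varying variance functions, Hakiki, Lee and Xiao \cite{HLX} conjectured an integral test for the polarity of points, and proved it for the functions $r^H(\log1/r)^\gamma$.

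We prove three results. Theorem \ref{thA} gives the conclusion of \cite{DLMX} without the covariance hypothesis and with a weaker substitute for the decomposition. Theorem \ref{thB}, our main result, is the capacity criterion for all $m$, $d$ and $F$. It covers every example in \cite{DLMX}. Theorem \ref{thC} treats variance functions other than powers and leads to the conjecture of \cite{HLX}.

The difficulty is to show that positive capacity is necessary, with no Markov property available. We estimate the volume of the set of translations that produce a hit. This volume is subadditive in the parameter set, and two nearby pieces overlap by a definite amount. Overlap is also the idea of L\'evy's proof that planar Brownian motion has zero area (see \cite{MP}). Here it yields the series law of an electrical network on a tree, and hence a capacity, as in Lyons \cite{Lyons}. The obstacle is that the volume might be carried by rare events of large oscillation. We rule this out in Proposition \ref{main} by bounding its $L^p$-norm in terms of a small power of its $L^{2p}$-norm.

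Section 2 contains the assumptions and the theorems. The volume estimates are in Section 3, and the theorems are deduced in Section 4. Section 5 verifies the assumptions for the examples.

The letters $C,c$ stand for positive constants that may change from line to line. They may depend on the field, on $m$, on the parameter intervals, and on a bounded region containing the target set. They never depend on the target set itself, on the levels, or on the parameters $K,L,p,A$ below. We write $|\cdot|$ for both the Euclidean norm and Lebesgue measure.

\section{Assumptions and the main results}

We assume that $T$ is a countable union of compact intervals $\prod_j[c_j,d_j]$, $c_j<d_j$. Fix increasing concave functions $\sigma_1,\dots,\sigma_k$ on $[0,\infty)$ such that $\sigma_j(0)=0$ and $\sigma_j(\Lambda s)\ge2\sigma_j(s)$ for some $\Lambda$ and all $s$. Their inverses $\ell_j$ satisfy $2\ell_j(r)\le\ell_j(2r)\le\Lambda\ell_j(r)$. Put
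\[
\Delta(x,y)=\max_j\sigma_j(|x_j-y_j|),\qquad B(x,r)=\{y:\Delta(x,y)\le r\},\qquad\Phi(r)=\prod_j\ell_j(r).
\]
The \emph{power case} is $\sigma_j(s)=s^{\alpha_j}$ with $0<\alpha_j<1$. Then $\Phi(r)=r^Q$, and $\Delta$ is equivalent to the metric of \cite{DLMX}.

Let $\HH$ be the Cameron--Martin space of $v_1$. It consists of the functions $h(x)=\E[\eta v_1(x)]$, with $\eta$ in the closed linear span of $v_1$, and $\|h\|=\|\eta\|_2$. For a function $f$ on a compact interval $U$, set
\[
\omega_n(f,x)=2^n\sup\{|f(y)-f(x)|:y\in U\cap B(x,2^{-n})\}.
\]

\begin{assumption}\label{a1}
For each compact interval $U\subset T$ there is $c_0$ such that
\[
\sum_{n\ge0}\omega_n(h,x)^2\le c_0^2\|h\|^2\qquad\text{for all }h\in\HH,\ x\in U.
\]
\end{assumption}

Taking for $\eta$ a normalized increment, we see that Assumption \ref{a1} implies
\begin{equation}\label{incr}
\|v_1(x)-v_1(y)\|_2\le C\Delta(x,y),\qquad x,y\in U.
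\end{equation}
The second assumption is a form of local nondeterminism. It says that two small balls can be shifted relative to each other at the natural cost.

\begin{assumption}\label{a2}
The set $T$ is open. For each compact $S\subset T$ and $\delta>0$ there is $\eps\in(0,1)$ with the following property. If $x,y\in S$ and $r=\Delta(x,y)\in(0,\eps]$, then some $h\in\HH$ with $\|h\|\le(\eps r)^{-1}$ equals $1$ on $B(x,\eps r)$ and vanishes on $B(y,\eps r)$ and on $S\setminus B(x,\delta)$.
\end{assumption}

\begin{lemma}\label{bands}
Suppose that on each compact interval $v_1=\sum_{l\ge0}w_l$, with independent centered Gaussian fields $w_l$. Suppose that, for some $\gamma>0$, whenever $\Delta(x,y)\le2^{-n}$,
\begin{align*}
\Big\|\sum_{i\le l}(w_i(x)-w_i(y))\Big\|_2&\le C2^{-n-\gamma(n-l)}\qquad(0\le l\le n),\\
\Big\|\sum_{i\ge l}(w_i(x)-w_i(y))\Big\|_2&\le C2^{-n-\gamma(l-n)}\qquad(n<l\le2n+1).
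\end{align*}
Then Assumption \ref{a1} holds. In particular, it follows from Assumption 2.1 of \cite{DLMX}.
\end{lemma}

\begin{proof}
Let $h$ correspond to $\eta$, and let $\eta_l$ be the projection of $\eta$ on the span of $w_l$, so that $\sum_l\|\eta_l\|_2^2\le\|h\|^2$. By independence, the increment of $w_l$ has norm at most that of any sum containing it. Hence
\[
\omega_n(h,x)\le C\sum_{l\le2n}2^{-\gamma|n-l|}\|\eta_l\|_2+C2^{-\gamma n}\|h\|,
\]
and Young's inequality gives Assumption \ref{a1}.

Assumption 2.1 of \cite{DLMX} provides an independently scattered decomposition $v(x)=v(\R_+,x)$. For $a_0\le a\le b\le\infty$, the increment of $v([0,a),\cdot)+v([b,\infty),\cdot)$ has $L^2$-norm at most $C(\sum_ja^{\gamma_j}|x_j-y_j|+b^{-1})$, where $\gamma_j=\alpha_j^{-1}-1$. Cut $\R_+$ at the points $2^l(a_0\vee1)$, $l\ge1$, to define the $w_l$. Since $|x_j-y_j|\le2^{-n(1+\gamma_j)}$, the choices $b=\infty$ and $a=a_0$ give the two bounds, with $\gamma=1\wedge\min_j\gamma_j$.
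\end{proof}

Our first theorem therefore contains Theorem 2.5 of \cite{DLMX}, and shows that Assumption 2.2 of that paper is not needed.

\begin{theorem}\label{thA}
In the power case, let $m\ge2$ and let Assumption \ref{a1} hold. Suppose that $(v_1(x^1),\dots,v_1(x^m))$ is non-degenerate whenever $x^1,\dots,x^m\in T$ are distinct. If $mQ\le(m-1)d$, then $\mathcal M_m=\varnothing$ a.s.
\end{theorem}

For a nonincreasing $f:[0,\infty)\to[1,\infty]$, let $\Cp_f(F)$ be the reciprocal of the infimum of the energy $\iint f(|z-z'|)\,\mu(dz)\mu(dz')$ over probability measures $\mu$ on $F$. Define
\[
G_m(u)=1+\int_{u\wedge1}^1\Big(\frac{\Phi(r)}{r^d}\Big)^m\frac{dr}r,\qquad G=G_1.
\]
In the power case, for $u\le1$, $G(u)$ is comparable to $u^{Q-d}$ if $d>Q$, to $\log(e/u)$ if $d=Q$, and to $1$ if $d<Q$.

\begin{theorem}\label{thB}
In the power case, let Assumptions \ref{a1} and \ref{a2} hold. For every $m\ge1$ and every Borel set $F\subset\R^d$,
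\[
\P(\mathcal M_m\cap F\ne\varnothing)>0\quad\Longleftrightarrow\quad\Cp_{G^m}(F)>0.
\]
\end{theorem}

When $d>Q$, this is the Riesz capacity of index $m(d-Q)$. For $F=\R^d$ and $m\ge 2$, the condition reads $mQ>(m-1)d$.

\begin{theorem}\label{thC}
Let Assumptions \ref{a1} and \ref{a2} hold, with general $\sigma_j$.
\begin{enumerate}
\item[(i)] For each compact interval $U\subset T$ and $a>0$, and all compact $F\subset[-a,a]^d$,
\[
c\,\Cp_G(F)\le\P(v(U)\cap F\ne\varnothing)\le C\,\Cp_G(F).
\]
In particular, points are polar if and only if $\int_0^1\Phi(r)r^{-d-1}dr=\infty$.
\item[(ii)] For $m\ge2$, $\mathcal M_m=\varnothing$ a.s.\ if and only if $\int_0^1\Phi(r)^mr^{-(m-1)d-1}dr=\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
For general $\sigma_j$ and $m\ge2$, our proofs show that $\Cp_{G^m}(F)>0$ is sufficient for $F$ to meet $\mathcal M_m$ with positive probability, and that $\Cp_{G_m}(F)>0$ is necessary. We do not close this gap for arbitrary $F$. Nor do we know whether Assumption \ref{a2} can be replaced by lower bounds on finite-dimensional conditional variances.
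\end{remark}

\section{Preliminaries}

Assumption \ref{a1} is in force from now on. Let $\bU=U_1\times\dots\times U_m$ be a product of compact intervals in $T$. We give it the metric $\max_i\Delta(x^i,y^i)$ and define balls and $\omega_n$ accordingly. Put $\bv(x)=(v(x^1),\dots,v(x^m))$.

For $n\ge n_0$, with $n_0$ large, bisect each side of each $U_i$ repeatedly until the pieces in direction $j$ have length in $(\ell_j(2^{-n})/2,\ell_j(2^{-n})]$. This divides $\bU$ into closed congruent \emph{cells of level $n$}, of diameter at most $2^{-n}$. Their number is $\mathcal N_n\asymp\Phi(2^{-n})^{-m}$. Each is divided into $b_n=\mathcal N_{n+1}/\mathcal N_n\le C$ cells of level $n+1$. A cell of level $n$ with center $x$ contains $B(x,2^{-n-2})$.

\begin{lemma}\label{osc}
For all $x\in\bU$, $n\ge0$ and $p\ge1$, $\|\omega_n(\bv,x)\|_p\le C\sqrt p$. Moreover, there are $K_0,c_1>0$ such that for every set $S$ of $L$ levels and every $K\ge K_0$,
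\[
\P\big(\omega_j(\bv,x)>K\text{ for at least half of the }j\in S\big)\le e^{-c_1K^2L}.
\]
\end{lemma}

\begin{proof}
A ball of radius $2^{-n}$ can be covered by $(2/t)^C$ balls of radius $t2^{-n}$, for $0<t\le1$. By \eqref{incr} and Dudley's entropy bound, $\E\,\omega_n(\bv,x)\le C$. By Assumption \ref{a1}, the seminorm $\Theta(f)=(\sum_{j\in S}\omega_j(f,x)^2)^{1/2}$ is bounded on the unit ball of the Cameron--Martin space of $\bv$, uniformly in $S$. Gaussian concentration \cite{Ledoux} gives
\[
\P(\Theta(\bv)>\E\Theta(\bv)+t)\le e^{-ct^2}.
\]
The case $L=1$ gives the first claim, and hence $\E\Theta(\bv)\le C\sqrt L$ in general. On the event in the second claim, $\Theta(\bv)>K\sqrt{L/2}$.
\end{proof}

Let $\DD_n(F)$ be the family of closed dyadic cubes of side $2^{-n}$ in $\R^d$ that meet $F$. The next lemma is the usual series and parallel law. We use the convention $1/0=\infty$.

\begin{lemma}\label{tree}
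Let $F$ be compact, let $n_1<n_2<\cdots$ be integers, and let $\varrho_l>0$, $a>0$ and $J_0\in\DD_{n_1}(F)$. Suppose that for infinitely many $N$ there are numbers $y(J)\in[0,\infty)$ with $y(J_0)\ge a$ and
\[
\frac1{y(J)}\ge\varrho_l+\Big(\sum_{J'\in\DD_{n_{l+1}}(F),\,J'\subset J}y(J')\Big)^{-1}\qquad(J\in\DD_{n_l}(F),\ l<N).
\]
Then some probability measure $\mu$ on $F$ satisfies $\sum_l\varrho_l\,(\mu\otimes\mu)\{|z-z'|<2^{-n_l}\}\le3^d/a$.
\end{lemma}

\begin{proof}
Give $J_0$ mass one, and divide the mass $\mu_J$ of each cube among its subcubes in proportion to $y$. Induction from the last level gives $\sum_{l<N}\varrho_l\sum_{J\in\DD_{n_l}(F)}\mu_J^2\le1/a$. Place the mass of each cube of the last level at a point of $F$ in that cube. Points at distance less than $2^{-n}$ lie in cubes of side $2^{-n}$ that touch, and each cube touches $3^d$ cubes, itself included. So the required bound holds for the sum over $l<N$. Take a weak limit in $N$.
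\end{proof}

In the rest of this section Assumption \ref{a2} also holds. Call $(U_1,\dots,U_m)$ a \emph{separated system} if, for some $\eps\in(0,1)$ and each $i$:
\begin{enumerate}
\item[(S1)] some $h\in\HH$ equals $1$ on $U_i$ and vanishes on the other $U_l$;
\item[(S2)] for distinct $x,y\in U_i$ and $r=\Delta(x,y)$, some $h\in\HH$ with $\|h\|\le(\eps r)^{-1}$ equals $1$ on $B(x,\eps r)$ and vanishes on $B(y,\eps r)$ and on the other $U_l$.
\end{enumerate}
Let $t^1,\dots,t^m\in T$ be distinct. Apply Assumption \ref{a2} to a compact neighborhood $S$ of these points, with $3\delta<\min_{i\ne l}\Delta(t^i,t^l)$. It shows that all sufficiently small intervals around the $t^i$ form a separated system; for (S1), take $x=t^i$ and one fixed nearby $y$. Hence countably many separated systems cover all $m$-tuples of distinct points.

We use these functions through the following duality. Let $\zeta_1,\dots,\zeta_q$ and a family $\mathcal V$ lie in the closed span of $v_1$. Suppose that $\eta_1,\dots,\eta_q$ in this span are orthogonal to $\mathcal V$, with $\E[\zeta_i\eta_l]=\delta_{il}$ and $\|\eta_l\|_2\le1/\rho$. Then
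\begin{equation}\label{dual}
\operatorname{Var}\Big(\sum_ia_i\zeta_i\,\Big|\,\mathcal V\Big)\ge\rho^2|a|^2/q.
\end{equation}
To see this, pair with $\sum_la_l\eta_l$ and use the Cauchy--Schwarz inequality.

Fix a separated system. We work in one of two situations.
\begin{enumerate}
\item[(I)] $\bU=U_1\times\dots\times U_m$, $D=md$, and $\GG$ is the trivial $\sigma$-algebra.
\item[(II)] $\bU=U_i$ for one $i$, $\bv=v$, $D=d$, and $\GG$ is generated by $v$ on the other intervals.
\end{enumerate}
For compact $I\subset\bU$ and $B\subset\R^d$, define
\[
R(I,B)=\{\bv(x)-(z,\dots,z):x\in I,\ z\in B\}\subset\R^D,\qquad V(I,B)=|R(I,B)|.
\]
The volume $V$ is subadditive in each argument.

\begin{lemma}\label{transfer}
If $B$ is a $\GG$-measurable compact set, then $\P(0\in R(\bU,B)\mid\GG)\le C\,\E[V(\bU,B)\mid\GG]$.
\end{lemma}

\begin{proof}
Fix $t\in\bU$. Condition on $\GG$ and on the increments of $v$ within each factor of $\bU$. This determines the set $R(\bU,B)-\bv(t)$. By (S1) and \eqref{dual}, the conditional density of $\bv(t)$ is bounded by a constant.
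\end{proof}

\begin{lemma}\label{overlap}
There is an integer $s\ge1$ with the following property. Let $B(x,2^{-j})\subset\bU$ with $j\ge n_0$, let $n\ge j+s$, and let $I_0$ be a cell of level $n$ containing $x$. There are another cell $I_1\subset B(x,2^{-j})$ of level $n$ and a $\sigma$-algebra $\FF\supset\GG$ such that the following holds. For $K\ge1$ and a $\GG$-measurable compact set $B$ of diameter at most $\sqrt d\,2^{-j}$, put
\[
X=V(I_0,B),\qquad Y=V(I_1,B),\qquad W=|R(I_0,B)\cap R(I_1,B)|.
\]
Then $X$ and $Y$ are $\FF$-measurable, and there is $\Omega_0\in\FF$ with
\[
\E[W\mid\FF]\ge e^{-CK^2}2^{jD}XY\1_{\Omega_0},\qquad\1_{\Omega_0}\ge\P(\omega_j(\bv,x)\le K\mid\FF)-e^{-K^2}.
\]
\end{lemma}

\begin{proof}
Choose $s$ with $2^{-s}\le\eps/2$, and $y$ with $\Delta(x^i,y^i)=2^{-j-1}$ in each factor. Let $I_1$ be a cell of level $n$ containing $y$. Let $\FF$ be generated by $\GG$ and the increments of $v$ within each factor of $I_0$ and within each factor of $I_1$. The sets $R_0=R(I_0,B)-\bv(x)$ and $R_1=R(I_1,B)-\bv(y)$ are $\FF$-measurable, and so are their volumes $X$ and $Y$.

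By (S2), \eqref{dual} and \eqref{incr}, the conditional law of $\zeta=\bv(y)-\bv(x)$ given $\FF$ is Gaussian, with covariance between $c4^{-j}\mathrm{Id}$ and $C4^{-j}\mathrm{Id}$. Let $\bar\zeta$ be its mean and $f$ its density. Since $W=|R_0\cap(R_1+\zeta)|$,
\[
\E[W\mid\FF]=\int_{R_0}\int_{R_1}f(a-b)\,db\,da.
\]
Let $\Omega_0=\{\P(\omega_j(\bv,x)\le K\mid\FF)>e^{-K^2}\}$. The second inequality of the lemma is then clear.

For a suitable $C$, the event $|\zeta-\bar\zeta|>CK2^{-j}$ has conditional probability at most $e^{-K^2}$. So on $\Omega_0$, with positive conditional probability, both $\omega_j(\bv,x)\le K$ and $|\zeta-\bar\zeta|\le CK2^{-j}$. These two bounds imply
\[
|\bar\zeta|+\sup_{a\in R_0,\,b\in R_1}|a-b|\le CK2^{-j}.
\]
The left side is $\FF$-measurable, so this holds a.s.\ on $\Omega_0$. There $f(a-b)\ge e^{-CK^2}2^{jD}$ for $a\in R_0$, $b\in R_1$.
\end{proof}

We come to the central estimate.

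\begin{proposition}\label{main}
In situation {\rm(I)}, $\E V(\bU,F)\le C\,\Cp_{G_m}(F)$ for all compact $F\subset[-a,a]^d$.
\end{proposition}

\begin{proof}
Fix $N>n_0$. A \emph{pair of level $n$}, $n_0\le n\le N$, consists of a cell $I$ of level $n$ and a cube $J\in\DD_n(F)$. Write $V(I,J)=V(I,F\cap J)$. By Lemma \ref{osc},
\begin{equation}\label{crude}
\|V(I,J)\|_p\le\Lambda_p2^{-nD},\qquad\Lambda_p=(Cp)^{D/2}\ge1.
\end{equation}
Set $\varphi(J)=2^{-ND}$ at level $N$. At a level $n<N$, define
\begin{equation}\label{phi}
\frac1{\varphi(J)}=2^{nD}+\Big(b_n\sum_{J'\in\DD_{n+1}(F),\,J'\subset J}\varphi(J')\Big)^{-1}.
\end{equation}
Then $\varphi\ge2^{-ND-1}$ at every level. Let
\[
M_p=1\vee\max_{(I,J)}\|V(I,J)\|_p/\varphi(J),
\]
so that $M_p\le2^{ND+1}\Lambda_p$. We shall prove that, uniformly in $N$ and $F$,
\begin{equation}\label{boot}
\log M_p\le Cp+\tfrac14\log M_{2p}\qquad(p\ge4).
\end{equation}

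\emph{Step 1: parameters.} Let $A\ge1\vee K_0^2$, to be chosen in Step 4, and put $K^2=Ap$. Let $L$ be the least positive integer with
\begin{equation}\label{L}
M_{2p}\,e^{-c_1AL/2}\le1/4.
\end{equation}
Put $H=L+s+1$ and $M=\exp(C_1(K^2+L))$, where $C_1$ is a large constant that does not depend on $A$, $p$, $N$ or $F$. We show by downward induction on the level that
\begin{equation}\label{ind}
\|V(I,J)\|_p\le M\varphi(J).
\end{equation}
Let $(I,J)$ have level $n$, and write $\varphi=\varphi(J)$ and $n'=n+H$. By \eqref{crude}, we may assume that $M\varphi<\Lambda_p2^{-nD}$. For $C_1$ large we have $M\ge8\Lambda_p2^{HD}$, and so $\varphi<2^{-n'D}/8$. In particular $n'<N$, and \eqref{ind} is available at level $n'$.

\emph{Step 2: $\varphi$ is almost additive.} For $n\le l\le n'$, let $S_l$ be the sum of $\varphi(J')$ over the pairs $(I',J')$ of level $l$ with $I'\subset I$ and $J'\subset J$. By \eqref{phi}, passing from $l$ to $l+1$ replaces each term $t$ by $t/(1-2^{lD}t)$. As long as $S_l\le2\varphi$, this gives $S_l\le S_{l+1}\le S_l+8\cdot2^{lD}\varphi^2$. By induction on $l$,
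\begin{equation}\label{add}
\varphi\le S_{n'}\le\varphi+8\cdot2^{n'D}\varphi^2\le2\varphi.
\end{equation}
The sum $S_{n'}$ has at most $C^H$ terms. Fix $J'\subset J$ in $\DD_{n'}(F)$ with $\varphi(J')\ge C^{-H}\varphi$, and put $u=M\varphi(J')$. Note that $2^{nD}u\le2\Lambda_p$.

\emph{Step 3: a gain from two cells.} We claim that there are distinct cells $I_0,I_1\subset I$ of level $n'$ with
\begin{equation}\label{gain}
\|V(I_0\cup I_1,J')\|_p\le2u-e^{-CK^2}2^{nD}u^2.
\end{equation}
Let $I_0$ contain the center $x$ of $I$, and put $X=V(I_0,J')$. By the induction hypothesis, $\|X\|_p\le u$. If $\E X^p\le u^p/2$, then $\|X\|_p\le u-u/(2p)$. In that case \eqref{gain} holds for any $I_1$, because $2^{nD}u\le2\Lambda_p$ and $p\le K^2$.

Suppose that $\E X^p>u^p/2$. Let $\mathcal B$ be the event that $\omega_j(\bv,x)>K$ for at least half of the levels $j=n+2,\dots,n+L+1$. By the Cauchy--Schwarz inequality, Lemma \ref{osc} and \eqref{L},
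\[
\E[X^p;\mathcal B]\le\big(M_{2p}\varphi(J')\big)^pe^{-c_1ApL/2}\le4^{-p}u^p.
\]
Averaging over these $L$ levels, we find one, say $j$, with
\[
\E[X^p;\omega_j(\bv,x)\le K]\ge\tfrac12\big(\tfrac12-4^{-p}\big)u^p.
\]
Apply Lemma \ref{overlap} with this $j$, the cell $I_0$ and $B=F\cap J'$. It gives $I_1$, $Y$, $W$ and $\Omega_0$, and $\|Y\|_p\le u$. Since $X$ is $\FF$-measurable and $K^2\ge p\ge4$,
\begin{equation}\label{mass}
\E[X^p;\Omega_0,\,X\ge u/2]\ge\big(\tfrac12(\tfrac12-4^{-p})-e^{-K^2}-2^{-p}\big)u^p\ge u^p/8.
\end{equation}
Now $V(I_0\cup I_1,J')=X+Y-W$, and $(t-w)^p\le t^p-t^{p-1}w$ for $0\le w\le t$. With $\kappa=e^{-CK^2}2^{nD}$, Lemma \ref{overlap} gives
\[
\E(X+Y-W)^p\le\E\big[(X+Y)^p-\kappa(X+Y)^{p-1}XY\1_{\Omega_0}\big].
\]
The integrand on the right never exceeds $2^{p-1}(X^p+Y^p)$. On $\Omega_0\cap\{X\ge u/2\}$ it is smaller by at least $(1\wedge\frac{\kappa u}4)X^p$. Indeed, if $Y\le X/2$, then $(X+Y)^p\le(3/2)^pX^p\le(2^{p-1}-1)X^p$. If $Y>X/2$, then the subtracted term is at least $\kappa uX^p/4$. By \eqref{mass},
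\[
\|X+Y-W\|_p\le2u\Big(1-\frac{1\wedge(\kappa u/4)}{8p2^p}\Big).
\]
Using again $2^{nD}u\le2\Lambda_p$ and $p\le K^2$, we obtain \eqref{gain}.

\emph{Step 4: proof of \eqref{boot}.} Split $(I,J)$ into pairs of level $n'$. Use \eqref{gain} for two of them and \eqref{ind} for the others. By \eqref{add},
\[
\|V(I,J)\|_p\le MS_{n'}-e^{-CK^2}2^{nD}u^2\le M\varphi+M2^{nD}\varphi^2\big(8\cdot2^{HD}-Me^{-CK^2}C^{-2H}\big).
\]
The last bracket is negative if $C_1$ is large enough, independently of $A$ and $p$. This proves \eqref{ind}, so $M_p\le M$. By the choice of $L$,
\[
\log M_p\le C_1Ap+C_1+\frac{2C_1}{c_1A}\log(4M_{2p}).
\]
Fixing $A\ge8C_1/c_1$ gives \eqref{boot}.

\emph{Step 5: conclusion.} Iterate \eqref{boot} along $p=4,8,16,\dots$. For fixed $N$ we have $\log M_p=O(\log p)$, so the remainder tends to zero. Therefore $M_4\le C$, uniformly in $N$ and $F$.

Put $y(J)=\mathcal N_n\varphi(J)$ at level $n$. By \eqref{phi}, these numbers satisfy the recursion of Lemma \ref{tree} with
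\[
\varrho_n=2^{nD}/\mathcal N_n\asymp(\Phi(2^{-n})2^{nd})^m.
\]
Moreover, $\theta:=\E V(\bU,F)\le C\sum_{J\in\DD_{n_0}(F)}y(J)\le C$, and this sum has a bounded number of terms. If $\theta>0$, one fixed cube has $y(J)\ge c\theta$ for infinitely many $N$. Since $G_m(u)\le C+C\sum_{n\ge n_0}\varrho_n\1_{\{u<2^{-n}\}}$, Lemma \ref{tree} gives a probability measure on $F$ with $G_m$-energy at most $C/\theta$.
\end{proof}

In the power case $G_m\asymp G^m$ unless $d=Q$. When $d=Q$ we need an estimate for targets that depend on the field.

\begin{proposition}\label{logcase}
In the power case with $d=Q$, consider situation {\rm(II)}, and let $F$ be a $\GG$-measurable compact set. Then $\P(v(\bU)\cap F\ne\varnothing,\ \Cp_G(F)=0)=0$.
\end{proposition}

\begin{proof}
Write $\E'=\E[\,\cdot\mid\GG]$. Here $\mathcal N_j\asymp2^{jd}$. For a $\GG$-measurable compact set $B$, let $Y_j=\sum_IV(I,B)$, the sum being over the cells of level $j$. Let $y_j=y_j(B)=\E'Y_j$. Both are nondecreasing in $j$. We show that, for all $n$ beyond an a.s.\ finite threshold that does not depend on $B$,
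\begin{equation}\label{block}
\frac1{y_n}\ge\frac{1-1/n}{y_{2n}}+cn\qquad\text{if }\operatorname{diam}B\le\sqrt d\,2^{-2n}.
\end{equation}
This is clear if $y_n<n^{-3}$, so assume $y_n\ge n^{-3}$.

Let $q=s+2$, and let $b$ bound the number of cells of level $j+q$ in a cell of level $j$. Fix $K\ge1\vee8K_0$ with $e^{-K^2}\le1/(64b)$. For a cell $I$ of level $j=j(I)\le2n-q$ with center $x_I$, apply Lemma \ref{overlap} to the ball $B(x_I,2^{-j-2})$ and cells of level $j+q$. Write $Z_I=X\wedge Y$, $W_I$ and $\Omega_I$ for the resulting objects. Call $I$ \emph{calm} if $\omega_{j+2}(v,x_I)\le K$. This holds if $\omega_j(v,x)\le K/8$ for some $x\in I$.

Put $L=\lfloor\sqrt n\rfloor$. Starting at level $n$, form $\lfloor n/(qL)\rfloor$ consecutive windows of levels $j_i=j_0+iq$, $0\le i\le L$. Call a cell $I'$ of level $j_L$ \emph{exceptional} if $\omega_{j_L}(v,x_{I'})>n$, or if at least half of its ancestors of levels $j_0,\dots,j_{L-1}$ are not calm. By Lemma \ref{osc}, this has probability at most $Ce^{-cL}$. We have
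\[
V(I',B)\le C2^{-j_Ld}(1+\omega_{j_L}(v,x_{I'}))^d.
\]
Let $\Xi_n$ be the sum of the right side over the exceptional cells of all windows. It does not depend on $B$, and $\E\Xi_n\le Ce^{-c\sqrt n}$. Hence a.s.\ $\E'\Xi_n\le n^{-4}$ for all large $n$. For such $n$, $y_{j_L}\le Cn^d$ in every window. So all but $O(\log n)$ windows satisfy $y_{j_L}\le2y_{j_0}$. Fix such a window. Sums over $I$ now run over the cells of levels $j_0,\dots,j_{L-1}$.

For each cell $I$ of level $j_0$, assign every point of $R(I,B)$ to the first cell $I'\subset I$ of level $j_L$, in a fixed order, whose set $R(I',B)$ contains it. Let $\mu(I')$ be the volume assigned to $I'$, reset to $0$ if $I'$ is exceptional. Extend $\mu$ additively. Then $\mu(I)\le V(I,B)$ for all cells of the window, and the total mass satisfies $|\mu|\ge Y_{j_0}-\Xi_n$.

Suppose that $|\mu|\ge n^{-4}$. Then $\mu/|\mu|$ has density at most $Cn^{d+4}$ with respect to the uniform distribution on the cells of level $j_L$. Its relative entropy is therefore $O(\log n)$. Call $I$ \emph{unbalanced} if one of its subcells of level $j(I)+q$ has mass less than $\mu(I)/(2b)$. For such $I$, the conditional distribution on the subcells has relative entropy at least $c$. The chain rule for entropy gives
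\[
\sum_{I\text{ unbalanced}}\mu(I)\le C|\mu|\log n,\qquad\text{whereas}\qquad\sum_{I\text{ calm}}\mu(I)\ge L|\mu|/2.
\]
For the cells that are not unbalanced, $Z_I\ge\mu(I)/(2b)$. Thus for large $n$, whatever the value of $|\mu|$,
\[
\sum_{I\text{ calm}}Z_I\ge\frac L{8b}(Y_{j_0}-\Xi_n-n^{-4}).
\]
The right side has conditional expectation at least $Ly_{j_0}/(16b)$. Also $\E'\sum_IZ_I\le Ly_{j_L}\le2Ly_{j_0}$. By Lemma \ref{overlap} and the choice of $K$, $\E'\sum_IZ_I\1_{\Omega_I}\ge Ly_{j_0}/(32b)$. Using that lemma again, and then the Cauchy--Schwarz inequality,
\[
y_{j_L}-y_{j_0}\ge\E'\sum_IW_I\ge c\,\E'\sum_I2^{j(I)d}Z_I^2\1_{\Omega_I}\ge c\,\frac{(Ly_{j_0})^2}{\sum_I2^{-j(I)d}}\ge cLy_{j_0}^2.
\]
Hence $1/y_{j_0}-1/y_{j_L}\ge cL$. Summing over the windows proves \eqref{block}.

For $n=2^l$ and $J\in\DD_{2n}(F)$, set $y(J)=y_n(F\cap J)\prod_{i\ge l}(1-2^{-i})$. By \eqref{block} and subadditivity in $B$, these numbers satisfy the recursion of Lemma \ref{tree} for large $l$, with $n_l=2^{l+1}$ and $\varrho_l=c2^l$. If $\E'V(\bU,F)>0$, then at each level some $y(J)$ is positive. Lemma \ref{tree} then gives a probability measure on $F$ of finite logarithmic energy. So $\E'V(\bU,F)=0$ a.s.\ on $\{\Cp_G(F)=0\}$, and Lemma \ref{transfer} finishes the proof.
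\end{proof}

\section{Proofs of Theorems \ref{thA}, \ref{thB} and \ref{thC}}

\begin{proof}[Proof of Theorem \ref{thA}]
Put $D=(m-1)d$, and regard $X(x)=(v(x^i)-v(x^1))_{2\le i\le m}$ as an $(m-1)\times d$ matrix. We begin with a regression, as in \cite{DMX}. Fix an $m$-tuple $t$ of distinct points and write
\[
X(x)=A(x)X(t)+Y(x),
\]
where $Y$ is independent of $X(t)$. The matrix $A$ is deterministic, $A(t)=\mathrm{Id}$, and its entries have the form $h(x^i)-h(x^1)$ with $h\in\HH$. Let $\bU\ni t$ be a product of compact intervals on which $A$ is invertible. Countably many such products cover all $m$-tuples of distinct points, so it suffices to show that $X$ has no zero in $\bU$.

Let $Z=-A^{-1}Y=X(t)-A^{-1}X$. Then $X(x)=0$ exactly when $Z(x)=X(t)$. Since $X(t)$ has a density and is independent of $Z$, it is enough to prove that $|Z(\bU)|=0$ a.s.

Fix $x\in\bU$. By Assumption \ref{a1}, $\omega_n(h,x^i)\to0$ for every $h\in\HH$. So $\liminf_n\omega_n(\bv,x)$ is unaffected by changing finitely many coefficients in the Karhunen--Lo\`eve expansion of $v$, and it is a.s.\ constant. Talagrand's small ball bound \cite[p.~257]{Ledoux}, \cite[Lemma 3.4]{DLMX} states that a centered Gaussian process with covering numbers at most $(a/r)^q$, $0<r\le a$, has oscillation at most $\eta a$ with probability at least $\exp(-C\eta^{-q})$, for $0<\eta<1$. By \eqref{incr}, it gives $\inf_n\P(\omega_n(\bv,x)\le\eta)>0$ for every $\eta>0$. The constant is therefore zero. Moreover,
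\[
\omega_n(Z,x)\le C\omega_n(\bv,x)+C\omega_n(A,x)\sup_{\bU}|\bv|,
\]
and $\omega_n(A,x)$ is uniformly bounded and tends to zero. Thus $\liminf_n\omega_n(Z,x)=0$ a.s., and $\|\omega_n(Z,x)\|_{2D}\le C$.

Fix $\eta>0$. Call a cell $I$ of level $l$ \emph{small} if $\operatorname{diam}Z(I)\le\eta2^{-l}$. The probability $p_n(x)$ that $x$ lies in no small cell of level at most $n$ tends to zero. Cover $\bU$ by the maximal small cells of level at most $n$, together with the remaining cells of level $n$. Since $mQ\le D$, a cell of level $l$ satisfies $2^{-lD}\le C|I|$. The images of the small cells therefore have total volume at most $C\eta^D$. We apply the Cauchy--Schwarz inequality to each remaining cell and obtain
\[
\E|Z(\bU)|\le C\eta^D+C\int_{\bU}p_n(x)^{1/2}dx.
\]
Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

For the other two theorems, fix a separated system and a compact set $F\subset[-a,a]^d$. Put $P(F)=\P(F\cap v(U_1)\cap\dots\cap v(U_m)\ne\varnothing)$.

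\begin{lemma}\label{two}
We have $c\,\Cp_{G^m}(F)\le P(F)\le C\,\Cp_{G_m}(F)$.
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{transfer} and Proposition \ref{main}.

The lower bound is the usual second moment argument. Let $\mu$ be a probability measure on $F$ with finite $G^m$-energy $\mathcal E$. Let $p_\delta$, $0<\delta\le1$, be the centered Gaussian density on $\R^{md}$ with covariance $\delta^2\mathrm{Id}$. Put
\[
\mathcal L_\delta=\int_F\int_{\bU}p_\delta\big(\bv(x)-(z,\dots,z)\big)\,dx\,\mu(dz).
\]
By (S1) and \eqref{dual}, $\E\mathcal L_\delta\ge c$.

Let $\Delta_i=\Delta(x^i,y^i)>0$. By (S1), (S2), \eqref{dual} and \eqref{incr}, the $2m$ variables $v_1(x^i)$ and $(v_1(y^i)-v_1(x^i))/\Delta_i$ have covariance between $c\,\mathrm{Id}$ and $C\,\mathrm{Id}$. This remains true if we add independent $N(0,\delta^2)$ variables to the $v_1(x^i)$ and $v_1(y^i)$ and replace $\Delta_i$ by $\rho_i=\Delta_i\vee\delta$. Hence the integrand of $\E\mathcal L_\delta^2$ at $(x,z,y,z')$ is at most
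\[
C\prod_i\rho_i^{-d}e^{-c|z-z'|^2/\rho_i^2}\le C\prod_i(\Delta_i\vee|z-z'|)^{-d}.
\]
Since $\int_{U_i}(\Delta(x^i,y)\vee u)^{-d}dy\le CG(u)$, we get $\E\mathcal L_\delta^2\le C\mathcal E$. The Paley--Zygmund inequality gives $\P(\mathcal L_\delta\ge c)\ge c/\mathcal E$. If $F\cap\bigcap_iv(U_i)$ is empty, then $\mathcal L_\delta\to0$ by compactness. So $P(F)\ge c/\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
For $m=1$, finitely many separated systems cover $U$, and $U$ contains one. So (i) follows from Lemma \ref{two}.

For (ii), put $g(r)=\Phi(r)r^{-d}$. The integral in question is $\mathcal I=\int_0^1g(r)^mr^{d-1}dr$. A probability measure $\mu$ on a fixed cube satisfies $(\mu\otimes\mu)\{|z-z'|<r\}\ge cr^d$ for $r\le1$, so its $G_m$-energy is at least $c\mathcal I$. If $\mathcal I=\infty$, Lemma \ref{two} gives $P(F)=0$ for every cube $F$ and every separated system. Hence $\mathcal M_m=\varnothing$ a.s.

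If $\mathcal I<\infty$, Hardy's inequality gives $\int_0^1G(u)^mu^{d-1}du\le C(1+\mathcal I)$. Lebesgue measure on a cube then has finite $G^m$-energy, and Lemma \ref{two} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Countably many separated systems account for all of $\mathcal M_m$. For each of them, $P$ is a Choquet capacity, so we may assume that $F$ is compact and lies in a unit dyadic cube. If $d\ne Q$, then $G_m\asymp G^m$ and Lemma \ref{two} gives the result. If $d=Q$, it remains to show that $P(F)>0$ implies $\Cp_{G^m}(F)>0$. We use the method of Peres \cite{Peres}.

Let $\partial$ be the boundary of the tree of dyadic subcubes, and let $\pi:\partial\to\R^d$ be the natural map. Let $|\xi\wedge\xi'|$ be the last level at which two rays agree. For closed $\Sigma\subset\partial$ and $j\ge1$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\Cp_{G^j}(\pi\Sigma)>0$;
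\item[(b)] $\Sigma$ carries a probability measure of finite energy for the kernel $(1+|\xi\wedge\xi'|)^j$.
\end{enumerate}
For (a)$\Rightarrow$(b), lift the measure and note that $1+|\xi\wedge\xi'|\le CG(|\pi\xi-\pi\xi'|)$. For the converse, count touching cubes as in Lemma \ref{tree}.

Retain each edge from level $n-1$ to level $n$ independently with probability $n/(n+1)$. Let $\Gamma_1,\dots,\Gamma_m$ be independent copies of the set of surviving rays, independent of $v$. Lyons' theorem \cite{Lyons} states that independent percolation on a tree leaves a ray of a closed set $\Sigma$ with positive probability if and only if $\Sigma$ has positive capacity for the kernel $1/\P(\xi\wedge\xi'\text{ is connected to the root})$. Thus (b) is equivalent to $\P(\Sigma\cap\Gamma_1\cap\dots\cap\Gamma_j\ne\varnothing)>0$.

For $0\le j\le m$, put
\[
\Sigma_j=\pi^{-1}\Big(F\cap\bigcap_{i>j}v(U_i)\Big)\cap\Gamma_1\cap\dots\cap\Gamma_j.
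\]
By assumption, $\P(\Sigma_0\ne\varnothing)>0$. Suppose that $\P(\Sigma_{j-1}\ne\varnothing)>0$. Let $\Sigma'$ be defined like $\Sigma_j$, but without $\Gamma_j$. Then $v(U_j)$ meets $\pi\Sigma'$ with positive probability. Given the $\Gamma_i$, the set $\pi\Sigma'$ is determined by $v$ on the intervals other than $U_j$. By Proposition \ref{logcase}, $\Cp_G(\pi\Sigma')>0$ with positive probability. As $\Gamma_j$ is independent of $\Sigma'$, it follows that $\P(\Sigma_j\ne\varnothing)>0$. The case $j=m$ gives $\Cp_{G^m}(F)>0$.
\end{proof}

\section{Examples}

\subsection{Fractional Brownian motion and sheets}

\begin{theorem}
Theorems \ref{thB} and \ref{thC} apply to fractional Brownian motion of index $H\in(0,1)$ on $\R^k\setminus\{0\}$, with $Q=k/H$. They also apply to the fractional Brownian sheet of index $(H_1,\dots,H_k)\in(0,1)^k$ on $(0,\infty)^k$, with $Q=\sum_jH_j^{-1}$.
\end{theorem}

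\begin{proof}
For the sheet, Assumption \ref{a1} follows from \cite[Lemma 5.1]{DLMX} and Lemma \ref{bands}. For fractional Brownian motion it is checked in Section \ref{stat}.

By the harmonizable representation, the Cameron--Martin space of fractional Brownian motion contains every $h\in C_c^\infty(\R^k\setminus\{0\})$, with $\|h\|^2\le C\int|\hat h(\xi)|^2|\xi|^{2H+k}d\xi$. Let $\psi$ be smooth, equal to $1$ near $0$, and supported in $(-\frac12,\frac12)^k$. Then $h=\psi((\cdot-x)/\rho)$, with $\rho=r^{1/H}$, has norm at most $C/r$. This gives Assumption \ref{a2}.

For the sheet, $\HH$ is the tensor product of the one-parameter spaces. Choose $j$ with $|x_j-y_j|=\rho=r^{1/H_j}$, and take
\[
h(w)=\psi((w_j-x_j)/\rho)\prod_{i\ne j}\chi(w_i-x_i).
\]
Here $\psi$ is as above in dimension one, and $\chi$ is a fixed smooth function with small support that equals $1$ near $0$. Again $\|h\|\le C/r$.
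\end{proof}

\subsection{Systems of stochastic heat and wave equations}

Let $N\ge1$, and let $0<\beta<N\wedge2$ or $N=\beta=1$. On $T=(0,\infty)\times\R^N$, let $v$ solve $\mathcal Av=\dot W$ with zero initial data, where $\mathcal A=\partial_t-\nabla_x^2$ or $\mathcal A=\partial_t^2-\nabla_x^2$. The noise has $d$ independent components and is white in time. Its spatial covariance is $|x-x'|^{-\beta}$, or it is white in space if $N=\beta=1$. Thus
\[
\E[v_1(t,x)v_1(t',x')]=c\int_0^{t\wedge t'}\!\!\int_{\R^N}g(t-s,\xi)g(t'-s,\xi)e^{i\xi\cdot(x-x')}|\xi|^{\beta-N}d\xi\,ds,
\]
with $g(t,\xi)=e^{-t|\xi|^2}$ or $g(t,\xi)=\sin(t|\xi|)/|\xi|$. Put $\alpha=(2-\beta)/2$. The exponent in each space variable is $\alpha$. The exponent in time is $\alpha/2$ for the heat equation and $\alpha$ for the wave equation.

\begin{theorem}
Theorems \ref{thB} and \ref{thC} apply, with $Q=(4+2N)/(2-\beta)$ for the heat equation and $Q=(2+2N)/(2-\beta)$ for the wave equation.
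\end{theorem}

For the wave equation, \cite{DLMX} required $\beta>1$ or $N=\beta=1$.

\begin{proof}
Define $w_l$ by cutting the spatial frequencies at $|\xi|=2^{l/\alpha}$, $l\ge1$. For bounded $t$ we have $\int_0^tg(s,\xi)^2ds\le C|\xi|^{-2}$. So the part of $v_1$ with $|\xi|>R$ has variance at most $CR^{-2\alpha}$. If $\Delta((t,x),(t',x'))\le\rho^\alpha$, then in both cases
\[
\int_0^\infty\big|g(t-s,\xi)e^{i\xi\cdot x}\1_{\{s<t\}}-g(t'-s,\xi)e^{i\xi\cdot x'}\1_{\{s<t'\}}\big|^2ds\le C\rho^2,
\]
uniformly in $\xi$. So the increment of the part with $|\xi|\le R$ has norm at most $C\rho R^{\beta/2}=C\rho^\alpha(\rho R)^{\beta/2}$. Lemma \ref{bands} gives Assumption \ref{a1}.

Put $q=(N-\beta)/2\ge0$. Duhamel's formula and the Cauchy--Schwarz inequality show that every $h\in C_c^\infty(T)$ belongs to $\HH$, with
\begin{equation}\label{CM}
\|h\|^2\le C\int_0^\infty\|\mathcal Ah(t,\cdot)\|_{\dot H^q}^2\,dt.
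\end{equation}
Let $(t_0,x_0)$ and $(t_1,x_1)$ be at distance $r=\rho^\alpha$. For the heat equation, take $h(t,x)=\psi((t-t_0)/\rho^2,(x-x_0)/\rho)$, with $\psi$ as in the previous proof. By scaling, \eqref{CM} gives $\|h\|^2\le C\rho^{\beta-2}=Cr^{-2}$.

For the wave equation we use a function that is locally a plane wave. Write $(t_1-t_0,x_1-x_0)=\rho(a,b)$, and choose a unit vector $e\in\R^N$ with $|a+e\cdot b|=|a|+|b|\ge1$. Take $\psi$ in dimension one. Let $f_0$ solve the homogeneous wave equation, with the Cauchy data of $\psi(t+e\cdot x)$ at $t=0$ multiplied by a smooth cutoff equal to $1$ on a large fixed ball. By finite speed of propagation, $f_0=\psi(t+e\cdot x)$ on $[-2,2]^{1+N}$.

Put $f(t,x)=f_0((t-t_0)/\rho,(x-x_0)/\rho)$ and $h=\chi f$. Here $\chi\in C_c^\infty(T)$ is a translate of a fixed function, equals $1$ near $(t_0,x_0)$, and is supported in the ball of radius $\delta$ around that point. For small $\eps$, $h$ takes the values required in Assumption \ref{a2}. Conservation of energy in $L^2$ and in $\dot H^q$ gives
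\[
\|\nabla_{t,x}f(t,\cdot)\|_{H^q}\le C\rho^{N/2-1-q}=C/r.
\]
Integrating in time gives the same bound for $\|f(t,\cdot)\|_{H^q}$ on bounded time intervals. Since $\mathcal Af=0$, the function $\mathcal Ah$ is a combination of $f$ and its first derivatives, with fixed smooth compactly supported coefficients. By \eqref{CM}, $\|h\|\le C/r$.
\end{proof}

\subsection{Fields with stationary increments}\label{stat}

We take the hypotheses of \cite{HLX}. The field $v$ is defined on $\R^k$, $v(0)=0$, and it has stationary increments with spectral measure $\nu$ and no linear part. There are $\delta_0>0$ and a continuous nondecreasing function $\sigma$, regularly varying at $0$ with index $H\in(0,1)$, such that
\begin{gather}
\|v_1(x)-v_1(y)\|_2\le C\sigma(|x-y|)\qquad(|x-y|\le\delta_0),\label{up}\\
\operatorname{Var}\big(v_1(x)\mid v_1(y):s\le|y-x|\le\delta_0\big)\ge c\sigma(s)^2\qquad(0<s\le|x|\wedge\delta_0).\label{slnd}
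\end{gather}
By standard properties of regular variation \cite[Section 1.5]{BGT}, we may replace $\sigma$ by a function that is comparable near $0$ and satisfies the conditions of Section 2. Take $\sigma_j=\sigma$ for all $j$, and write $\ell=\sigma^{-1}$. The last assertion below is the conjecture in Section 1 of \cite{HLX}.

\begin{theorem}
A compact set $F$ is polar for $v$ on $\R^k\setminus\{0\}$ if and only if $\Cp_G(F)=0$. In particular, points are polar if and only if $\int_0^{\delta_0}s^{k-1}\sigma(s)^{-d}ds=\infty$.
\end{theorem}

\begin{proof}
Averaging the square of \eqref{up} over $|x-y|\le s$ gives $\int(1\wedge s^2|\xi|^2)\,\nu(d\xi)\le C\sigma(s)^2$. Cut the spectrum at $|\xi|=1/\ell(2^{-l})$, $l\ge1$. The part above the $l$th cut has increments of norm at most $C2^{-l}$. When $\Delta(x,y)\le2^{-n}$, the part below it has increments of norm at most $C2^{-l}\ell(2^{-n})/\ell(2^{-l})$. For $l\le n$ and $1<1+\gamma<1/H$, Potter's bounds give $\ell(2^{-n})/\ell(2^{-l})\le C2^{-(1+\gamma)(n-l)}$. So Lemma \ref{bands} applies, and Assumption \ref{a1} holds.

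We next derive Assumption \ref{a2} locally, using Malgrange's classical division argument. Fix $x_0\ne0$ and let $T'=\{|y-x_0|<(\delta_0\wedge|x_0|)/4\}$. For small $s$, \eqref{slnd} gives $h_s\in\HH$ with
\[
\|h_s\|\le C/\sigma(s),\qquad h_s(x_0)=1,\qquad h_s(y)=0\ \text{ for }s\le|y-x_0|\le\delta_0.
\]
Let $\psi_s(u)=h_s(x_0+su)\1_{\{|u|\le1\}}$. By \eqref{up} and Potter's bounds, the $\psi_s$ are uniformly H\"older continuous, and $\psi_s(0)=1$. So they lie in a uniformly compact family of nonzero continuous functions supported in the unit ball.

For each member of this family, the Fourier transform is a nonzero entire function. It therefore has no zero on some circle $\{e^{i\theta}\zeta:\theta\in\R\}$, $\zeta\in\mathbb C^k$. By compactness, there are finitely many circles such that each $|\hat\psi_s|$ is at least $c$ on one of them.

Let $x\in T'$, $E_1=T'\cap\{|y-x|\le s\}$ and $E_2=T'\cap\{|y-x|\ge3s\}$. Let $\lambda$ be a finitely supported signed measure on $E_1\cup E_2$ of total mass zero. The function
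\[
f(w)=\int_{E_1}\psi_s\Big(\frac{y-x}s-w\Big)\lambda(dy)
\]
vanishes for $|w|>2$. For $|w|\le2$ it equals $\int h_s(x_0+y-x-sw)\,\lambda(dy)$. By stationarity of the increments,
\[
\sup|f|\le\Theta:=C\sigma(s)^{-1}\Big\|\int v_1\,d\lambda\Big\|_2.
\]
Now $\hat f(\zeta)=\hat\psi_s(-\zeta)\hat\lambda_1(\zeta)$, where $\lambda_1$ is the image of $\lambda|_{E_1}$ under $y\mapsto(y-x)/s$. Thus $|\hat\lambda_1|\le C\Theta$ on one of the circles. The mean value property gives $|\lambda(E_1)|=|\hat\lambda_1(0)|\le C\Theta$. By the Riesz representation theorem, there are $h\in\HH$ and $\kappa\in\R$ with
\begin{equation}\label{plateau}
\|h\|+|\kappa|\le C/\sigma(s),\qquad h=\kappa+1\text{ on }E_1,\qquad h=\kappa\text{ on }E_2.
\end{equation}

Call $x_0$ \emph{regular} if some $h^*\in\HH$ equals $1$ near $x_0$. In that case Assumption \ref{a2} holds on a small ball around $x_0$: take $s=|x-y|/4$ in \eqref{plateau} and use $h-\kappa h^*$. If $x_0$ is not regular, then \eqref{plateau} with $x=x_0$ forces $\kappa=-1$ for every small $s$. All other points of $T'$ are then regular. So there are only countably many irregular points.

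At each irregular point, $v$ has a density. Sets of zero capacity are Lebesgue null, since $G(|\cdot|)$ is locally integrable. Hence these points can be ignored, and Theorem \ref{thC}(i) gives the first assertion. The second follows because, by Fubini's theorem, $\int_0\ell(r)^kr^{-d-1}dr$ and $\int_0s^{k-1}\sigma(s)^{-d}ds$ converge or diverge together.
\end{proof}

\end{document}
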